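\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[teo]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\DC}{\mathrm{D}}
\newcommand{\Dqc}{\mathrm{D}_{\mathrm{qc}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Qs}{\mathcal{Q}}
\newcommand{\Rr}{\mathcal{R}}
\renewcommand{\O}{\mathscr{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
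\newcommand{\END}{\mathcal{E}nd}
\newcommand{\HOM}{\mathcal{H}om}
\let\Re\relax
\let\Im\relax
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Supp}{Supp}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Stability conditions and contractions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to Y$ be a contraction of a smooth complex projective variety. We construct Bridgeland stability conditions on $X$ whose central charge is the large volume one, with the ample class replaced by a large multiple of a class pulled back from $Y$. They have the full support property. If the fibres of $f$ have dimension at most one, we determine exactly the $B$-fields for which they exist, and we show that they are limits of geometric stability conditions. Such $B$-fields exist if and only if $R^1f_*\O_X=0$.

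For fibres of any dimension, we prove that a relative tilting bundle is sufficient, and that it is necessary formally locally on $Y$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Two classes $\beta,\omega\in N^1(X)_\R$ define a central charge
\[ Z_{\beta,\omega}(E)=-\int_X e^{-i\omega}\ch^\beta(E),\qquad \ch^\beta=e^{-\beta}\ch. \]
When $n=2$ and $\omega$ is ample, this is the central charge of the stability condition $\sigma_{\beta,\omega}$ of \cite{Bri08,AB13}. That stability condition is \emph{geometric}: the sheaves $\O_x$ are stable of the same phase. Our starting point is the following theorem on degenerations of $\omega$.

\begin{teo}[Vilches, {\cite[Theorem 1.3]{Vil25}}]\label{teo:vilches}
Let $f\colon X\to Y$ be a birational morphism from a smooth projective surface to a normal one, and let $\eta$ be a rational ample class on $Y$. Suppose that each connected component of the exceptional locus is an ADE configuration, or a chain of rational curves $C_i$ in which $C_i$ meets fewer than $-C_i^2$ others. Then $Z_{\beta,f^*\eta}$ is the central charge of a pre-stability condition for general rational $\beta$. If all components are chains and $\beta$ lies in a certain open set, it has the support property and is the limit of the $\sigma_{\beta,\omega}$.
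\end{teo}

Since \cite{Li26}, stability conditions are known to exist in every dimension, so one can ask for more.

\begin{question}\label{question}
Let $f\colon X\to Y$ be a contraction in any dimension, and let $\eta$ be ample on $Y$. For which $\beta$ is $Z_{\beta,f^*\eta}$ the central charge of a limit of geometric stability conditions?
\end{question}

On surfaces, the cases treated apart from Theorem \ref{teo:vilches} include K3 surfaces \cite{Bri08}, smooth blow-downs \cite{Tod13,Tod14}, a single negative rational curve \cite{TX22}, and an ADE point \cite{Cho24}. All of these rely on the Bogomolov inequality or its K3 refinement. For extremal contractions of threefolds, Toda \cite{Tod13} proposed conjectural stability conditions of this shape.

In higher dimension, the closest result we know is due to Chou \cite{Cho26}. For several kinds of contractions, he lifts stability conditions on $Y$ to \emph{weak} stability conditions on $X$, for which the kernel of $f_*$ has mass zero. For $f=\mathrm{id}$, see \cite{Li26,LLL26} for existence, \cite{Che26} for the full support property, and \cite{Ope26} for prescribed central charges on Calabi--Yau threefolds.

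Our main result answers Question \ref{question}, for large $\eta$, when the fibres have dimension at most one. Fix the pullback $L$ of a very ample line bundle on $Y$, and put $\lambda=c_1(L)$. Call a nonzero sheaf $E$ supported on finitely many fibres \emph{$\beta$-null} if $\ch_n^\beta(E)=0$ and $\ch_n^\beta(E')\le0$ for all subsheaves $E'\subset E$. Set
\[ \Omega_f=\text{the interior of }\{\beta\in N^1(X)_\R:\text{there is no $\beta$-null sheaf}\}. \]
Throughout, $\Stab(X)$ consists of stability conditions with the support property for the whole numerical Grothendieck group.

\begin{teo}\label{teo:main}
Let $f\colon X\to Y$ be a contraction whose fibres have dimension at most one. For $\beta\in N^1(X)_\R$, the following are equivalent.
\begin{enumerate}[label=(\alph*)]
\item $\beta\in\Omega_f$.
\item For all real $t\gg0$ there is $\overline\sigma_{\beta,t\lambda}\in\Stab(X)$ with central charge $Z_{\beta,t\lambda}$, for which tensoring with $L$ moves phases by less than $1/10$, and with the following property. For every ample $\omega$ near $t\lambda$, the deformation of $\overline\sigma_{\beta,t\lambda}$ with central charge $Z_{\beta,\omega}$ is geometric, with points of phase one.
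\item For some $t>0$ there is $(Z_{\beta,t\lambda},\Ps)\in\Stab(X)$ with $\O_x\in\Ps(1)$ for all $x$, and $\Ps(1)\otimes L\subset\Ps(>0)$.
\end{enumerate}
Moreover, $\Omega_f$ is nonempty if and only if $R^1f_*\O_X=0$.
\end{teo}

The morphism need not be birational, and nothing is assumed about $K_X$ or the shape of the fibres. The last condition in (c) is mild. It holds, for instance, when tensoring with $L$ does not lower phases, which is the Bayer property of \cite{Li26}. On a surface the restriction on $t$ disappears, so Theorem \ref{teo:main} contains Theorem \ref{teo:vilches} and supplies the support property in all of its cases.

\begin{cor}\label{cor:surfaces}
Let $n=2$ and $\beta\in\Omega_f$. For every $t>0$, the $\sigma_{\beta,\omega}$ converge in $\Stab(X)$ as $\omega\to t\lambda$. In the situation of Theorem \ref{teo:vilches}, $\Omega_f$ contains every $\beta$ such that $(\beta-K_X/2).\Gamma\notin\Z$ for all positive roots $\Gamma$ of the ADE components and all subchains $\Gamma$ of the other components.
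\end{cor}

The construction also works for larger fibres. Let $\DC_f\subset\DC^b(X)$ consist of the objects supported on finitely many fibres. A vector bundle $P$ is \emph{$f$-tilting} if $R^jf_*\END(P)=0$ for $j>0$ and $f_*(P^\vee\otimes-)$ is conservative on $\Dqc(X)$. We then let $\A_P\subset\DC_f$ consist of the objects $E$ with $\RHom(P,E)$ concentrated in degree zero.

\begin{teo}\label{teo:tilting}
Let $f$ be any contraction and $P$ an $f$-tilting bundle. Let $\gamma$ be a real combination of Chern characters with $\int\gamma\ch(E)>0$ for all nonzero $E\in\A_P$, such as $\ch(P^\vee)\td(X)$. For all $t\gg0$ there is $\sigma=(Z,\Ps)\in\Stab(X)$ with $Z(E)=-\int e^{-it\lambda}\gamma\ch(E)$, such that:
\begin{enumerate}
\item Tensoring with $L$ moves phases by less than $1/10$.
\item $\A_P$ is a Serre subcategory of $\Ps(1)$. All $\O_x$ lie in it, and $\O_x,\O_{x'}$ are S-equivalent exactly when $f(x)=f(x')$.
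\item If $P$ is $f$-globally generated and has $\O_X$ as a summand, then $\sigma$ is a limit of geometric stability conditions.
\end{enumerate}
\end{teo}

For example, Toda's theorem on $(-1)$-curves extends as follows.

\begin{cor}\label{cor:blowup}
Let $f$ be the blow-up of a smooth projective variety along a smooth connected subvariety of any codimension $r\ge2$. Then statement (b) of Theorem \ref{teo:main} holds with $\beta=0$.
\end{cor}

In the opposite direction, \cite[Theorem 1.4]{Vil25} shows that a limit on a surface cannot contract a smooth curve of positive genus. We prove a local converse to Theorem \ref{teo:tilting}.

\begin{teo}\label{teo:converse}
Let $f$ be any contraction, and let $(Z,\Ps)\in\Stab(X)$ have $Z$ real on $\DC_f$ and $\O_x\in\Ps(1)$ for all $x$. Assume that the Harder--Narasimhan factors of objects of $\DC_f$ lie in $\DC_f$. This is true in Theorem \ref{teo:tilting}, and whenever tensoring with $L$ does not lower phases. Then $X\times_Y\Spec\widehat\O_{Y,y}$ carries a tilting bundle for each closed point $y$. In particular, $R^jf_*\O_X=0$ for all $j>0$.
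\end{teo}

For fibres of dimension at least two, this falls short of an equivalence: we do not know whether the local tilting bundles can be replaced by a global one. Also, for $n\ge3$ our bound on $t$ is not effective, and we do not compare the geometric stability conditions in (b) with those of \cite{Li26}.

The proof uses no Bogomolov-type inequality, except to reach small $t$ on surfaces. For $\beta\in\Omega_f$ we first build a tilting bundle adapted to $\beta$, extending the one that Van den Bergh \cite{VdB04} attached to Bridgeland's perverse sheaves \cite{Bri02}. This step uses the Kronecker modules of \cite{AK07} and a dimension count in the spirit of \cite{PR03}. The bundle gives a functor to $\DC^b(\P^M)$, along which we transport Li's stability conditions by Polishchuk's method \cite{Pol07}. His criterion holds only up to a small error. We remove the error by adapting the proof of the deformation theorem \cite{Bri07,Bay19}, and this lets us prescribe the central charge. (Stability conditions on twisted derived categories, a related problem, are constructed in \cite{LiZ26}.)

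\subsection{Structure of the paper}
Section \ref{sec:prelim} collects background. Section \ref{sec:heart} constructs the heart on the fibres and its tilting bundle, and proves the necessity statements. Theorem \ref{teo:tilting} is proved in Section \ref{sec:tilting}, and Theorem \ref{teo:main} and the corollaries in Section \ref{sec:final}.

\subsection{Conventions}
A contraction is a morphism onto a normal projective variety with $R^0f_*\O_X=\O_Y$. Pullbacks, pushforwards and tensor products are derived. We fix $Y\subset\P^M$ with $M\ge1$, write $g\colon X\to\P^M$ for the composite, and take $L=g^*\O(1)$. The pullback of any rational ample class on $Y$ is a multiple of such a $\lambda$. We put $\Coh_f=\Coh(X)\cap\DC_f$, write $[E]=\ch_{n-1}(E)$, and fix a very ample divisor $h$ on $X$. We abbreviate Harder--Narasimhan to HN.

\section{Preliminaries on stability conditions}\label{sec:prelim}

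\subsection{Basic facts}\label{subsec:basic}
Fix a norm on $K_{\rm num}(X)_\R$. The support property for $\sigma=(Z,\Ps)$ says that $\kappa(\sigma)=\sup\norm{E}/|Z(E)|$, taken over semistable $E$, is finite. The \emph{mass} of an object is the sum of $|Z|$ over its HN factors. The \emph{distance} between two slicings is the supremum of the differences between the largest, or the smallest, phases of an object. By the deformation theorem \cite{Bri07,Bay19}, a ball around $Z$ whose radius depends only on $\kappa(\sigma)$ lifts to a neighbourhood of $\sigma$, and the slicing moves by $O(\norm{Z'-Z})$.

We often use that vectors in a fixed sector of angle less than $\pi$ have total length bounded by a multiple of the length of their sum.

\begin{lemma}[cf.\ {\cite[\S9]{Bri08}}]\label{lem:points}
Suppose that $\O_x\in\Ps(1)$ for all $x$. Let $\sigma'=(Z',\Ps')$ be close enough to $\sigma$, with $Z'(\O_x)$ real. If $\Im Z'(G)>0$ for every nonzero proper subobject $G$ of every $\O_x$ in $\Ps(1)$, then all $\O_x$ are $\sigma'$-stable of phase one.
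\end{lemma}

\begin{proof}
Filter $\O_x$ by its $\sigma'$-stable factors, and filter these by their HN factors for $\sigma$. The resulting pieces have $\sigma$-phases close to $1$, and their central charges add up to $Z(\O_x)$. Their classes therefore lie in a finite set independent of $x$ and $\sigma'$. For $\sigma'$ close enough, they all have $\sigma$-phase exactly $1$. So the first $\sigma'$-stable factor is a subobject of $\O_x$ in $\Ps(1)$. Its $\sigma'$-phase is close to $1$ and at least $1$, so it is all of $\O_x$.
\end{proof}

We also need three facts on t-structures.
\begin{enumerate}[label=(T\arabic*)]
\item In $\Dqc$, the closure of a set of compact objects under $[1]$, extensions and coproducts is the aisle of a t-structure \cite[Theorem A.1]{AJS03}.
\item Applied to a bounded t-structure on the compact objects, this gives an extension whose heart is the Ind-completion of the original heart, and whose cohomology functors commute with coproducts \cite[Proposition 2.13]{AGH19}. The same holds with supports in a closed subset. If the original heart is noetherian, it is closed under subobjects in the new one.
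\item If $\Im(e^{-i\pi\psi}Z)$ has discrete image, then $\Ps((\psi,\psi+1])$ is noetherian \cite[Proposition 5.0.1]{AP06}.
\end{enumerate}

\subsection{Li's construction}
Let $A$ be the $M$-th power of an elliptic curve, with product principal polarization $\Theta$. Let $\pi\colon A\to\P^M$ be the quotient by $(\Z/2)^M\rtimes S_M$. If $H$ is the hyperplane class, then $\pi^*H\equiv2\Theta$. The next statement is \cite[Theorems 5.1, 5.2 and 6.3, Lemma 5.3 and the formulas after it]{Li26}. Part (1) is due there to Y.~Liu, Fu--Li--Zhao and Li--Macr\`i--Perry--Stellari--Zhao.

\begin{teo}\label{teo:li}
Let $(a,b)\in\Q_{>0}\times\Q$. On $A$, use the lattice given by the degrees of $\ch$ against products of the coordinate divisors.
\begin{enumerate}
\item Every stability condition on $A$ is geometric. There is a unique one, $\sigma^{a,b}$, with central charge $Z_{b\Theta,a\Theta}$ and points of phase one.
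\item $\sigma^{a,b}\otimes\O(\Theta)=\sigma^{a,b+1}$. An object $F$ is $\sigma^{m^2a,m^2b}$-semistable of phase $\phi$ if and only if $[m]_*F$ is $\sigma^{a,b}$-semistable of phase $\phi$.
\item There is a stability condition on $\P^M$ with central charge $Z_{b\Theta,a\Theta}\circ\pi^*$, for which $F$ is semistable of phase $\phi$ if and only if $\pi^*F$ is so for $\sigma^{a,b}$.
\end{enumerate}
\end{teo}

For a square $q=m^2$, let $(Z_q,\Qs_q)$ be the stability condition on $\P^M$ obtained from $\sigma^{2q,0}$, rescaled so that $Z_q=-\int e^{-iqH}\ch$. Write $m_q$ for its mass, and put $\norm{F}_q=\max_jq^j|H^j\ch_{M-j}(F)|$.

\begin{prop}\label{prop:PM}
\begin{enumerate}
\item Zero-dimensional sheaves lie in $\Qs_q(1)$.
\item $\norm{F}_q\le Cm_q(F)$ for all $F$, with $C$ independent of $q$.
\item The distance between $\Qs_q$ and $\Qs_q\otimes\O(1)$ tends to $0$ as $q\to\infty$.
\item Given $R$, for $q\gg0$ every $F$ with $m_q(F)\le R$ has finite support.
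\end{enumerate}
\end{prop}

\begin{proof}
Part (1) holds because $\pi$ is finite and flat. The functor $[m]_*\pi^*$ takes HN filtrations for $\Qs_q$ to HN filtrations for $\sigma^{2,0}$, and $[m]_*$ multiplies $\Theta^j\ch_{M-j}$ by $q^j$. So (2) is the support property of $\sigma^{2,0}$. Likewise, the distance in (3) is at most the distance between $\sigma^{2,0}$ and $\sigma^{2,2/q}$. This tends to zero, by the deformation theorem and the uniqueness in Theorem \ref{teo:li}(1).

For (4) we may assume that $F$ is stable. We have $M!\,H^j\ch_{M-j}\in\Z$. So by (2), for $q\gg0$ the class of every semistable object of mass at most $2R$ is a multiple of the class of a point. Thus $F$ has integral phase $\phi$, and $F(1)$ has the same class as $F$. By (3), $F(1)$ has phases near $\phi$, hence mass at most $2R$. Its HN factors then have integral phases, so $F(1)\in\Qs_q(\phi)$.

A linear form that does not vanish on all of $\Supp F$ gives a nonzero map $F\to F(1)$. This map is injective in $\Qs_q(\phi)$, and it is surjective because the central charges agree. Hence $\Supp F$ misses a hyperplane, and is finite.
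\end{proof}

\section{The heart on the fibres}\label{sec:heart}

\subsection{Tilting bundles}
For a vector bundle $Q$, put $\Phi_Q=g_*(Q^\vee\otimes-)$. Let $P$ be $f$-tilting, and let $\Rr=f_*\END(P)$. Then $f_*(P^\vee\otimes-)$ identifies $\Dqc(X)$ with the derived category of quasi-coherent $\Rr$-modules, and $\DC^b(X)$ with the bounded complexes with coherent cohomology; see \cite[Theorem 7.6]{HV07} and \cite[\S3]{VdB04}. In particular:
\begin{itemize}
\item $E\in\Dqc(X)$ lies in $\DC^b(X)$ if and only if $\Phi_PE\in\DC^b(\P^M)$.
\item $\A_P$ is the category of $\Rr$-modules of finite length, and is a heart in $\DC_f$.
\item Locally projective $\Rr$-modules correspond to bundles that are, locally on $Y$, summands of sums of copies of $P$. We call these \emph{$P$-projective}. As $X$ is smooth, coherent $\Rr$-modules have finite locally projective resolutions. So $P$-projective bundles generate $K(X)$.
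\end{itemize}

\begin{lemma}\label{lem:criterion}
Let $\A\subset\DC_f$ be the heart of a bounded t-structure that contains all $\O_x$. Let $P\in\DC^b(X)$ be such that $\RHom(P,E)$ is nonzero and concentrated in degree zero for every nonzero $E\in\A$. Then $P$ is an $f$-tilting bundle and $\A=\A_P$. The same holds after base change to $\Spec\widehat\O_{Y,y}$.
\end{lemma}

\begin{proof}
Taking $E=\O_x$ shows that $P$ is a vector bundle. Write $\Phi=\Phi_P$. This functor is t-exact for $\A$ and conservative on $\DC_f$. Let $K=g^*\O_y$, which near the fibre over $y$ is a Koszul complex of trivial bundles in degrees $\le0$.

For $E\in\A$, the complex $\RHom(P\otimes K,E)=\RHom(P,E\otimes K^\vee)$ lies in degrees $\ge0$. So $P\otimes K$ lies in degrees $\le0$ for $\A$, and $\Phi(P)\otimes\O_y=\Phi(P\otimes K)$ lies in $\DC^{\le0}$. By Nakayama's lemma, $R^jf_*\END(P)=0$ for $j>0$.

Next, let $E\in\DC^b(X)$ with $\Phi E\in\DC^{\le0}$. Then $E\otimes K$ lies in degrees $\le0$ for $\A$, so it has no maps to $\O_x[j]$ for $j<0$. Hence $E\otimes K\in\DC^{\le0}$ for all $y$, and $E\in\DC^{\le0}$.

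Now let $E\in\DC^b(X)$ be arbitrary, and let $\mathcal H^j(\Phi E)$ be the top cohomology sheaf of $\Phi E$. For $m\gg0$, some map $(P\otimes L^{-m})^{\oplus N}[-j]\to E$ is surjective on $\mathcal H^j\Phi$. Its cone is sent by $\Phi$ to $\DC^{\le j-1}$. Iterating gives triangles $G\to E\to E'$, with $G$ built from twists of $P$ by powers of $L$, and $E'\in\DC^{\le-k}$ for $k$ as large as we like. As $E$ is perfect, $E\to E'$ is eventually zero, and then $E$ is a summand of $G$. So the twists of $P$ generate, and $\Phi$ is conservative on $\Dqc(X)$. Finally, $\A\subset\A_P$ are both hearts, hence equal. The same argument works over $\widehat\O_{Y,y}$.
\end{proof}

\subsection{The heart attached to $\beta$}\label{subsec:Abeta}
In this subsection and the next, the fibres have dimension at most one and $\beta\in\Omega_f$. Put $b=\beta-K_X/2$. By Riemann--Roch, on $\DC_f$ we have
\[ d(E):=\ch_n^\beta(E)=\chi(E)-b.[E]. \]
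Consider the slope $\mu(E)=d(E)/h.[E]$ on $\Coh_f$, which is $+\infty$ in dimension zero. A semistable sheaf of finite slope $s$ is $(\beta+sh)$-null. So for some $\delta\in(0,1]$, no semistable sheaf has $|\mu|<\delta$. The semistable sheaves of positive and of negative slope generate a torsion pair $(\T,\F)$, and
\begin{equation}\label{eq:gap}
d(T)\ge\delta\,h.[T]\quad(T\in\T),\qquad d(F)\le-\delta\,h.[F]\quad(F\in\F).
\end{equation}
Let $\A_\beta=\langle\F[1],\T\rangle$ be the tilted heart in $\DC_f$. It contains all $\O_x$. Its nonzero objects have $d\ge\delta$, so it has finite length. By \eqref{eq:gap}, the torsion pair does not change under small perturbations of $\beta$.

\begin{lemma}\label{lem:simples}
Every simple object of $\A_\beta$ is $S$ or $S[1]$, for a sheaf $S$ whose proper subsheaves lie in $\F$. These sheaves form a bounded family $\mathcal S$, and they satisfy $h.[S]\le1/\delta$.
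\end{lemma}

\begin{proof}
A simple object is $S\in\T$ or $S[1]\in\F[1]$. In the first case, a subsheaf of $S$ lying in $\T$ is a subobject in $\A_\beta$. So proper subsheaves lie in $\F$ in both cases.

Take $x\in\Supp S$. In the first case there is a nonzero map $S\to\O_x$, which is injective in $\A_\beta$. In the second case $S$ is pure of dimension one, so $\Ext^1(\O_x,S)\neq0$, and we get a surjection $\O_x\to S[1]$. Either way $|d(S)|\le d(\O_x)=1$, and \eqref{eq:gap} gives $h.[S]\le1/\delta$. So the $S$ are pure, have finitely many Hilbert polynomials, and have subsheaves of bounded slope. They are bounded by \cite[Theorem 3.3.7]{HL10}.
\end{proof}

\subsection{A tilting bundle adapted to $\beta$}

\begin{prop}\label{prop:bundle}
There is an $f$-tilting bundle $P$ with $\A_P=\A_\beta$.
\end{prop}

\begin{proof}
We may perturb $\beta$ so that it is rational.

\emph{Step 1. For $a\gg0$, every nonzero $G\in\F$ with $h.[G]\le1/\delta$ satisfies}
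\begin{equation}\label{eq:sections}
h^0(G(ah))<(b+ah).[G].
\end{equation}
By the HN filtration we may assume that $G$ is semistable. By boundedness there is $a_0$ such that $H^1$ vanishes for semistable sheaves of multiplicity at most $1/\delta$ and slope at least $a_0$. Take $a\ge a_0+1$. If $\mu(G)+a\ge a_0$, then $h^0(G(ah))=d(G)+(b+ah).[G]$, and $d(G)<0$. Otherwise choose $j>a$ with $\mu(G)+j\in[a_0,a_0+1)$. Then
\[ h^0(G(ah))\le h^0(G(jh))=(b+(\mu(G)+j)h).[G]<(b+ah).[G]. \]

\emph{Step 2. Kronecker modules.} Fix $D=ah$ as in Step 1, such that $b+D$ is ample and $H^1(S(D))=0$ for all $S\in\mathcal S$. Let $D'$ be a divisor of class $N(b+D)$, with $N$ large and divisible. For $S\in\mathcal S$, put
\[ V_0=H^0(S(D)),\qquad V_1=H^0(S(D+D')),\qquad B=H^0(\O(D')). \]
Consider pairs of subspaces $V\subset V_0$ and $V'\subset V_1$ with $VB\subset V'$, and set $\theta(V,V')=(N+1)\dim V-\dim V'$. Riemann--Roch gives $\theta(V_0,V_1)=Nd(S)$. We claim that
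\begin{equation}\label{eq:theta}
\begin{aligned}
&\theta(V,V')\le-1&&\text{if $S\in\F$ and $V\ne0$,}\\
&\theta(V,V')\le\theta(V_0,V_1)-1&&\text{if $S\in\T$ and $(V,V')\ne(V_0,V_1)$.}
\end{aligned}
\end{equation}
Let $S_V\subset S$ be the image of $V\otimes\O(-D)$. These sheaves, and the kernels of the maps onto them, form a bounded family independent of $N$. So for $N\gg0$ we have $VB=H^0(S_V(D+D'))$, of dimension $\chi(S_V(D+D'))$. Therefore
\[ \theta(V,V')\le N\bigl(h^0(S_V(D))-(b+D).[S_V]\bigr)+h^1(S_V(D)). \]
If $0\ne S_V\in\F$, this is negative for $N\gg0$, uniformly, by \eqref{eq:sections} and boundedness. That proves the first line of \eqref{eq:theta}. By Lemma \ref{lem:simples} it also proves the second when $S_V\ne S$, because $\theta(V_0,V_1)>0$. If $S_V=S$, then $V'=V_1$ and $V\neq V_0$, and the second line is clear.

\emph{Step 3. A general two-term complex.} Let $p=k(N+1)$, and let $P$ be the cone of a map
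\[ u\colon\O(-D-D')^{\oplus k}\to\O(-D)^{\oplus p}. \]
Then $\RHom(P,S)$ is the complex $u_S\colon V_0^p\to V_1^k$ in degrees $0$ and $1$. We claim that for $k\gg0$ and general $u$, the map $u_S$ is injective for all $S\in\mathcal S\cap\F$ and surjective for all $S\in\mathcal S\cap\T$.

Fix $S\in\mathcal S\cap\F$, and let $v\in V_0^p$ have entries spanning $V\ne0$. The linear map $u\mapsto u_S(v)$ has image $(VB)^k$. So $u_S(v)=0$ imposes $k\dim VB$ conditions on $u$. For given $V$, the vector $v$ depends on $p\dim V$ parameters, and $V$ depends on at most $c$ parameters, with $c$ independent of $k$ and $S$. Hence the $u$ for which $u_S$ is not injective have codimension at least
\[ \min_{V\ne0}\bigl(-k\,\theta(V,VB)\bigr)-c\ge k-c. \]
For $S\in\mathcal S\cap\T$, apply the same count to the transpose of $u_S$. A nonzero subspace of $V_1^\vee$ and its product with $B$ have annihilators $V'$ and $V$, which form a pair different from $(V_0,V_1)$. The codimension is now at least the minimum of $k(\theta(V_0,V_1)-\theta(V,V'))-c$, which is again at least $k-c$.

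The map $u_S$ depends only on $u$ and the multiplication $V_0\otimes B\to V_1$. The multiplications satisfying \eqref{eq:theta} form constructible subsets of finitely many affine spaces, which do not depend on $k$. For $k\gg0$, the bad loci therefore do not cover the space of all $u$. This proves the claim.

Thus $\RHom(P,E)$ is concentrated in degree zero for simple $E\in\A_\beta$, hence for all $E\in\A_\beta$. Its dimension is $kNd(E)$, which is positive for $E\neq0$. Lemma \ref{lem:criterion} concludes.
\end{proof}

\subsection{Necessity}\label{subsec:necessity}
The next lemma, valid for any $f$, is close to the arguments on local t-structures in \cite{AP06}.

\begin{lemma}\label{lem:local}
Let $G\to E\to G'$ be a triangle with $E\in\DC_f$. If $\Hom(G\otimes L,G')=0$ and $\Hom(G,G'[-1])=0$, then $G,G'\in\DC_f$.
\end{lemma}

\begin{proof}
Choose a linear form $s$ on $\P^M$ that does not vanish at any point of $g(\Supp E)$. Then $s\colon E\to E\otimes L$ is invertible. By the first vanishing, its inverse lifts to a map $u\colon G\otimes L\to G$. By the second, $u\circ s=\mathrm{id}_G$. Restricting to a point where $s$ vanishes shows that this point is not in $\Supp G$. So $g(\Supp G)$ misses a hyperplane, and is finite.
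\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}, (c)$\Rightarrow$(a)]
Let $E\in\Coh_f$. We first show that $E\in\Ps([0,1])$, as in \cite[Lemma 10.1]{Bri08}. If $G\in\Ps(>1)$, then $\Hom(G,\O_x[j])=0$ for $j\le0$. So $G\in\DC^{\le-1}$ and $\Hom(G,E)=0$. If $G\in\Ps(<0)$, then $\Hom(\O_x,G[j])=0$ for $j\le1$. By Serre duality, $G$ is a complex of vector bundles in degrees $\ge2-n$. As $\dim\Supp E\le1$, we get $\Hom(E,G)^\vee=H^n(G^\vee\otimes E\otimes\omega_X)=0$.

Since $Z_{\beta,t\lambda}(E)=-\ch_n^\beta(E)$ is real, the HN filtration of $E$ is a triangle $G_1\to E\to G_0$ with $G_j\in\Ps(j)$. By Lemma \ref{lem:local}, both $G_j$ lie in $\DC_f$. We have $G_1\in\DC^{\le0}$, because $\Hom(G_1,\O_x[j])=0$ for $j<0$. Suppose that the lowest cohomology sheaf of $G_0$ sits in degree $l$. It has depth at most one at a point $x$ of its support, so $\Hom(\O_x,G_0[j])\ne0$ for $j=l$ or $j=l+1$. These groups vanish for $j\le0$, so $l\ge0$. The triangle is therefore a short exact sequence of sheaves.

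By the support property, there is a neighbourhood of $\beta$, independent of $E$, on which $\ch_n^{\beta'}(G_1)>0$ if $G_1\ne0$, and $\ch_n^{\beta'}(G_0)<0$ if $G_0\ne0$. If $E$ were $\beta'$-null for such a $\beta'$, we would get $G_1=0$ and then $\ch_n^{\beta'}(E)<0$. This is absurd, so $\beta\in\Omega_f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:converse}]
If tensoring with $L$ does not lower phases, Lemma \ref{lem:local} applies to every truncation of an object of $\DC_f$. In Theorem \ref{teo:tilting} the hypothesis follows from part (2). This justifies the remark in the statement.

Let $\DC_y$ consist of the objects supported over $y$. As $Z$ is real on $\DC_f$, the category $\A=\Ps(1)\cap\DC_y$ is a heart in $\DC_y$. It has finite length by the support property. Put $R=\widehat\O_{\P^M,y}$ and $\widehat X=X\times_{\P^M}\Spec R$. By (T2), the t-structure extends to the objects of $\Dqc(\widehat X)$ supported on the closed fibre. Let $J$ be the sum of the injective hulls of the simple objects in its heart, and let $\Gamma$ be local cohomology along the closed fibre. By Brown representability there is $I\in\Dqc(\widehat X)$ with
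\[ \Hom(E,I)=\Hom(\mathcal H^0_\A(\Gamma E),J)\qquad\text{for all }E\in\Dqc(\widehat X). \]
For nonzero $E\in\A$, the complex $\RHom(E,I)$ is nonzero, finite-dimensional, and concentrated in degree zero.

Let $G$ be a vector bundle on $\widehat X$. The complex of $R$-modules $\RHom(G,I)$ is derived complete, because $\Gamma(G[1/r])=0$ for $r$ in the maximal ideal. Its derived reduction modulo the maximal ideal is $\RHom(G\otimes K^\vee,I)$, with $K=g^*\O_y$, and this has finite-dimensional total cohomology. By the derived Nakayama lemma, $\RHom(G,I)$ has finitely generated total cohomology. Embedding $\widehat X$ in a projective space over $R$ and using Beilinson's resolution, we conclude that $I\in\DC^b(\widehat X)$.

The duality $E\mapsto E^\vee[n]$ fixes the $\O_x$. So Lemma \ref{lem:criterion} applies to the dual heart of $\A$ and $P=I^\vee[n]$, and shows that $P$ is a tilting bundle. The trace splits $\O$ off $\END(P)$, so $H^j(\widehat X,\O)=0$ for $j>0$.
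\end{proof}

\section{Proof of Theorem \ref*{teo:tilting}}\label{sec:tilting}

Throughout this section, $\eps=1/100$.

\subsection{Correcting an approximate slicing}
Suppose that we are given bounded t-structures $(\U_\phi,\V_\phi)$ on $\DC^b(X)$, for $\phi\in\R$. Our convention is that $\Hom(\U_\phi,\V_\phi)=0$, and that every $E$ sits in a triangle $E_{>\phi}\to E\to E_{\le\phi}$ with outer terms in $\U_\phi$ and $\V_\phi$. Assume that $\U_\phi$ decreases with $\phi$ and that $\U_{\phi+1}=\U_\phi[1]$. Put $\D(\phi,\phi']=\U_\phi\cap\V_{\phi'}$.

\begin{lemma}\label{lem:correct}
Let $Z\colon K_{\rm num}(X)\to\C$ be additive, and let $C>0$. Suppose that whenever $\phi'-\phi\le3/4$, every nonzero $E\in\D(\phi,\phi']$ satisfies $\norm{E}\le C|Z(E)|$, and $Z(E)$ is nonzero with phase in $(\phi-\eps,\phi'+\eps)$. Then there is $(Z,\Ps)\in\Stab(X)$ with $\Ps(\phi)\subset\D(\phi-3\eps,\phi+3\eps]$ for all $\phi$.
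\end{lemma}

\begin{proof}
The hypothesis has the following consequence.
\begin{itemize}
\item[($*$)] For fixed $E$ and $\phi'-\phi\le3/4$, only finitely many classes of objects $E'$ occur in triangles $E'\to E\to E''$ with $E',E''\in\D(\phi,\phi']$.
\end{itemize}

\emph{Step 1. A torsion pair.} In the heart $\B=\D(-\frac12,\frac12]$, each $|\phi|<\frac12$ defines a torsion pair $(\D(\phi,\frac12],\D(-\frac12,\phi])$. Let $\T'$ consist of the objects whose nonzero quotients have $\Im Z>0$. Let $\F'$ consist of those whose subobjects have $\Im Z\le0$. Both classes are closed under extensions, $\Hom(\T',\F')=0$, and
\[ \D(\eps,\tfrac12]\subset\T'\subset\D(-\eps,\tfrac12],\qquad\D(-\tfrac12,-\eps]\subset\F'\subset\D(-\tfrac12,\eps]. \]
To see that $(\T',\F')$ is a torsion pair, it is thus enough to decompose an object $E\in\D(-\eps,\eps]$.

The subobjects of $E$ that lie in $\D(-\eps,\eps]$ have quotients in $\D(-\eps,\frac12]$. By ($*$), they have finitely many classes. Among those with maximal $\Im Z$, choose $E'$ with minimal $\Re Z$. Any subobject $G\subset E$ satisfies
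\[ \Im Z(G)\le\Im Z(G_{>-\eps})\le\Im Z(E'), \]
and the first inequality is strict unless $G=G_{>-\eps}$. Hence $E/E'\in\F'$. Suppose that $G\subsetneq E'$ has $\Im Z(E'/G)\le0$. Then both inequalities are equalities, so $G\in\D(-\eps,\eps]$ and $Z(E'/G)$ is real. As $E'/G\in\D(-\eps,\frac12]$, it is positive. This contradicts the choice of $E'$, so $E'\in\T'$.

\emph{Step 2. The heart.} Let $\A=\langle\F'[1],\T'\rangle$. Then $\D(\eps,1-\eps]\subset\A\subset\D(-\eps,1+\eps]$. A nonzero object of $\F'$ with $\Im Z=0$ has $Z>0$, so $Z$ is a stability function on $\A$. Let $\phi\in[\eps,1-\eps]$. With respect to $\A$, the category $\U_\phi$ lies in degrees $\le0$ and $\V_\phi$ lies in degrees $\ge0$. So for $E\in\A$, the triangle $E_{>\phi}\to E\to E_{\le\phi}$ is a short exact sequence in $\A$.

\emph{Step 3. HN filtrations.} Fix $E\in\A$ and $R\in\R$, and consider the subobjects $G\subset E$ with $\Re Z(G)\le R$. The object $G_{>1/2}$ is a subobject of $E_{>1/2}$, and both it and the quotient lie in $\D(\frac12,1+\eps]$. By ($*$), it has finitely many possible classes. Then $Z(G_{\le1/2})$ has real part bounded above, imaginary part in $[0,\Im Z(E)]$, and phase less than $\frac12+\eps$. So it is bounded, and $G$ has finitely many possible classes.

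An infinite chain of subobjects of $E$ with increasing phases would have real parts bounded above. So would the kernels of an infinite chain of quotients with decreasing phases. Neither chain can exist, and HN filtrations exist by \cite[Proposition 2.4]{Bri07}.

\emph{Step 4. Semistable objects.} Let $E\in\A$ be semistable of phase $\psi\in(0,1]$. If $\psi\le1-2\eps$, then $E_{>\psi+\eps}$ is a subobject of $E$. If it were nonzero, it would have phase greater than $\psi$, as one sees by truncating at $\frac12$ and using the hypothesis. So $E\in\V_{\psi+\eps}$. If $\psi>1-2\eps$, then $E\in\V_{1+\eps}\subset\V_{\psi+3\eps}$. The same argument with quotients gives $E\in\U_{\psi-3\eps}$. The support property now follows from the hypothesis.
\end{proof}

\subsection{Choosing the tilting bundle}
For a vector bundle $Q$, put $\gamma_Q=\ch(Q^\vee)\td(X)$, so that $\int\gamma_Q\ch(E)=\chi(Q,E)$. We regard classes such as $\gamma$ and $\gamma_Q$ as linear forms on $K_{\rm num}(X)$.

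The simple objects of $\A_P$ have finitely many numerical classes. Indeed, they are modules of bounded dimension, since $\Rr$ is coherent. So $\chi(Q,-)$ is bounded on them for each $P$-projective $Q$, and such bundles generate $K(X)$.

\begin{lemma}\label{lem:cone}
There are $P$-projective bundles $Q_1=P,Q_2,\dots,Q_r$, whose classes span $K_{\rm num}(X)_\R$, and real numbers $a_j>0$ and $a_j'$, such that $\gamma=\sum_j(a_j+a_j'\lambda)\gamma_{Q_j}$.
\end{lemma}

\begin{proof}
The forms that are positive on the simple objects make up an open cone. Start with a spanning family containing $P$, and subtract from $\gamma$ a small positive multiple of the sum of its forms. The result is still in the cone. So it is a positive combination of forms $\gamma_{Q_+}-\gamma_{Q_-}$ in the cone, with $Q_\pm$ both $P$-projective. It suffices to show that each such difference is, modulo $\lambda$, a positive multiple of some $\gamma_Q$ with $Q$ a $P$-projective bundle.

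Take $k\ge\max(1,\dim Y)$, and take $m$ such that $f_*\HOM(Q_-,Q_+)(m)$ is globally generated. A map
\[ u\colon(Q_-\otimes L^{-m})^{\oplus k}\to Q_+^{\oplus k} \]
is split injective near $y$ if and only if it induces a surjection $\Hom(Q_+,S)^k\to\Hom(Q_-,S)^k$ for each of the finitely many simple objects $S$ over $y$. By projectivity and global generation, every linear map between these two spaces is induced by some $u$. The non-surjective ones have codimension at least $k(\chi(Q_+,S)-\chi(Q_-,S))+1>\dim Y$. So a general $u$ is split injective near every $y$. Its cokernel $Q$ is $P$-projective, and $\gamma_Q=k(\gamma_{Q_+}-e^{m\lambda}\gamma_{Q_-})$.
\end{proof}

We now replace $P$ by $\bigoplus_jQ_j$, which is $f$-tilting and has the same category $\A_P$. We write $\Phi=\Phi_P=\bigoplus_j\Phi_{Q_j}$.

\subsection{Transporting t-structures}

\begin{lemma}\label{lem:transport}
For all large squares $q$, there are bounded t-structures $(\U_\phi,\V_\phi)$ on $\DC^b(X)$, with $\U_\phi$ decreasing and $\U_{\phi+1}=\U_\phi[1]$, such that
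\[ \V_\phi=\Phi^{-1}\Qs_q(\le\phi),\qquad\Phi^{-1}\Qs_q(>\phi)\subset\U_\phi\subset\Phi^{-1}\Qs_q(>\phi-\eps/2). \]
\end{lemma}

\begin{proof}
The left adjoint of $\Phi$ is $\Psi=P\otimes g^*(-)$, and $\Phi\Psi=\Rr\otimes-$. On $\P^M$, the sheaf $\Rr$ has a finite left resolution by sums of line bundles. By Proposition \ref{prop:PM}(3), for $q\gg0$ and all $\phi$ we have
\[ \Phi\Psi\,\Qs_q(>\phi)\subset\Qs_q(>\phi-\eps/2). \]
Write $\widehat\Qs_q$ for the extensions to $\Dqc(\P^M)$ given by (T2). By (T1), the objects $\Psi\Qs_q(>\phi)$ generate a t-structure $(\widehat\U_\phi,\widehat\V_\phi)$ on $\Dqc(X)$. Adjunction gives $\widehat\V_\phi=\Phi^{-1}\widehat\Qs_q(\le\phi)$. As $\Phi$ commutes with coproducts, $\Phi\widehat\U_\phi\subset\widehat\Qs_q(>\phi-\eps/2)$.

We show that this t-structure restricts to $\DC^b(X)$. Let $U\to E\to V$ be the truncation of $E\in\DC^b(X)$. Since $Z_q$ takes values in $\Q[i]$, by (T3) there is $\psi\in(\phi-1,\phi-\eps/2)$ such that $\Qs_q((\psi,\psi+1])$ is noetherian. For the extension of this heart, $\Phi U$ lies in degrees $\le0$ and $\Phi V$ lies in degrees $\ge0$. Hence $\tau^{\le-1}\Phi U\cong\tau^{\le-1}\Phi E$, and $\mathcal H^0(\Phi U)$ is a subobject of $\mathcal H^0(\Phi E)$. By (T2), both lie in $\DC^b(\P^M)$. So $\Phi U\in\DC^b(\P^M)$, and $U\in\DC^b(X)$.

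Finally, suppose that $\Phi E\in\Qs_q(>\phi)$. Then $\Phi V$ is an extension of $\Phi E$ and $\Phi U[1]$, so it lies in both $\Qs_q(>\phi)$ and $\Qs_q(\le\phi)$. Thus $V=0$ and $E\in\U_\phi$. Boundedness follows from the inclusions just proved.
\end{proof}

\subsection{The central charge and the points}

\begin{proof}[Proof of Theorem \ref{teo:tilting}]
Let $q=\lfloor\sqrt t\rfloor^2$, so that $t/q\to1$ as $t\to\infty$. Let $Z$ be as in the statement, and put $Z^0=\sum_ja_jZ_q\circ\Phi_{Q_j}$. By Lemma \ref{lem:cone} and Grothendieck--Riemann--Roch,
\[ Z(E)=-\sum_j\int_{\P^M}e^{-itH}(a_j+a_j'H)\td(\P^M)\ch(\Phi_{Q_j}E). \]
The coefficient of $H^l$ in $e^{-itH}(a_j+a_j'H)\td(\P^M)-a_je^{-iqH}$ is $o(q^l)$. By Proposition \ref{prop:PM}(2), uniformly in $E$,
\begin{equation}\label{eq:error}
|Z(E)-Z^0(E)|\le o(1)\,m_q(\Phi E).
\end{equation}
The norm $\norm{E}$ is bounded by a multiple of $\max_j|\chi(Q_j,E)|$, hence by a multiple of $m_q(\Phi E)$.

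Let $E\in\D(\phi,\phi']$ be nonzero, with $\phi'-\phi\le3/4$. All $\Phi_{Q_j}E$ lie in $\Qs_q((\phi-\eps/2,\phi'])$, and they are not all zero. As the $a_j$ are positive, $Z^0(E)$ has phase in this interval, and $|Z^0(E)|$ is at least a fixed multiple of $m_q(\Phi E)$. By \eqref{eq:error}, for $t\gg0$ the phase of $Z(E)$ lies in $(\phi-\eps,\phi'+\eps)$, and
\begin{equation}\label{eq:mass}
m_q(\Phi E)\le C_1|Z(E)|,
\end{equation}
with $C_1$ independent of $t$. So Lemma \ref{lem:correct} applies, and gives $\sigma=(Z,\Ps)\in\Stab(X)$.

Taking orthogonals in that lemma gives $\U_\phi\subset\Ps(>\phi-3\eps)$ and $\V_\phi\subset\Ps(\le\phi+3\eps)$. By Lemma \ref{lem:transport}, the extreme phases of any $E$ for $\Ps$ and of $\Phi E$ for $\Qs_q$ then differ by at most $4\eps$. As $\Phi(E\otimes L)=(\Phi E)(1)$, part (1) follows from Proposition \ref{prop:PM}(3).

Let $S\in\A_P$ be simple. Then $Z(S)=-\int\gamma\ch(S)$ is negative, and is bounded independently of $S$ and $t$. Since $\Phi S\in\Qs_q(1)$, each stable factor $G$ of $S$ has phase within $4\eps$ of $1$. Hence $|Z(G)|\le2|Z(S)|$. By \eqref{eq:mass} and Proposition \ref{prop:PM}(4), $\Phi G$ has finite support for $t\gg0$. Its phases are within $8\eps$ of $1$, so it is a sheaf by Proposition \ref{prop:PM}(1). Thus all stable factors of $S$ lie in $\A_P$. As $S$ is simple there, it is stable, and its phase is $1$. It follows that $\A_P$ is a Serre subcategory of $\Ps(1)$.

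The sheaf $\O_x$ corresponds to the $\Rr$-module $P^\vee|_x$, supported at $y=f(x)$. The multiplicities of its simple factors are the ranks at $x$ of idempotents of $\Rr\otimes\C(y)$ acting on $P^\vee|_{f^{-1}(y)}$. These ranks are constant, because the fibre is connected. This proves (2).

For (3), return to the original bundle $P$. By global generation, every nonzero submodule of $\Hom(P,\O_x)$ contains the line $\Hom(\O_X,\O_x)$. So the form $\theta=\rk(P)\chi(\O_X,-)-\chi(P,-)$ vanishes on $\O_x$ and is positive on its nonzero proper subobjects. By Lemma \ref{lem:points}, the deformation with central charge $Z+is\theta$ is geometric for small $s>0$.
\end{proof}

\section{Proof of Theorem \ref*{teo:main} and its corollaries}\label{sec:final}

\subsection{The main theorem}
We begin with an observation on null sheaves. A $\beta$-null sheaf $E$ of minimal multiplicity has $\ch_n^\beta<0$ on its nonzero proper subsheaves. So every nonzero endomorphism is invertible, and $\Hom(E,E)=\C$. In particular, $E$ is a sheaf on a single scheme-theoretic fibre $X_y$.

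\begin{proof}[Proof of Theorem \ref{teo:main}]
Assume (a), and take $P$ from Proposition \ref{prop:bundle}. The class $\gamma=e^{-\beta}$ is positive on $\A_P=\A_\beta$. So Theorem \ref{teo:tilting} gives $\overline\sigma_{\beta,t\lambda}$ for $t\gg0$. A nonzero proper subobject $G$ of $\O_x$ in $\Ps(1)$ lies in $\A_\beta$, and the cohomology sequence shows that it is a sheaf. It is not zero-dimensional, since then $\ch_n^\beta(G)\ge1$. Thus $\Im Z_{\beta,\omega}(G)=\omega.[G]>0$ for ample $\omega$, and Lemma \ref{lem:points} gives (b).

Statement (b) implies (c), because being semistable of phase one is a closed condition. The implication (c)$\Rightarrow$(a) was proved in Subsection \ref{subsec:necessity}.

If $\Omega_f\ne\emptyset$, then $\O_X$ is a summand of $\END(P)$, so $R^1f_*\O_X=0$. Conversely, suppose that $R^1f_*\O_X=0$. Since $R^2f_*$ vanishes on sheaves, $H^1(\O_C)=0$ for every subscheme $C$ of a fibre. These subschemes have bounded degree. So there is a nonempty open set of $\beta$ for which $b=\beta-K_X/2$ is ample and $b.[C]<1$ for all such $C$. Suppose that $E$ is a null sheaf of minimal multiplicity for one of these $\beta$. Then $\chi(E)=b.[E]>0$, so $E$ has a nonzero section. Its image is some $\O_C$, and $\ch_n^\beta(\O_C)=h^0(\O_C)-b.[C]>0$. This is a contradiction, so the open set lies in $\Omega_f$.
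\end{proof}

\subsection{Surfaces}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
A geometric stability condition on a surface is determined by its central charge and the phase of points; see \cite[\S10]{Bri08} and \cite[\S5]{Del25}. So for large $t_1$, the deformations in Theorem \ref{teo:main}(b) are the $\sigma_{\beta,\omega}$, and these converge as $\omega\to t_1\lambda$. We must show that the $\sigma_{\beta,s\omega}$ also converge, for any fixed $s>0$.

A $\sigma_{\beta,\omega}$-semistable object $E$ satisfies $(\omega.\ch_1^\beta)^2\ge2\omega^2\ch_0\ch_2^\beta$ by \cite[Theorem 6.13]{MS17}. Therefore
\[ |Z_{\beta,\omega}(E)|^2\ge\tfrac14(\omega^2\ch_0)^2+\tfrac12(\omega.\ch_1^\beta)^2\ge\tfrac14\Bigl|\tfrac{d}{dx}\big|_{x=0}Z_{\beta,e^x\omega}(E)\Bigr|^2. \]
For small $x$, the HN factors for $\sigma_{\beta,\omega}$ of a $\sigma_{\beta,e^x\omega}$-semistable object lie in a sector of width $O(|x|)$. It follows that $\kappa(\sigma_{\beta,e^x\omega})\le(1+2|x|+O(x^2))\kappa(\sigma_{\beta,\omega})$. Integrating gives
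\[ \kappa(\sigma_{\beta,s\omega})\le\max(s,1/s)^2\,\kappa(\sigma_{\beta,\omega}), \]
which stays bounded as $\omega\to t_1\lambda$. So for some ample $\omega_0$ near $t_1\lambda$, the ball that lifts through $\sigma_{\beta,s\omega_0}$ contains $Z_{\beta,s\omega}$ for all $\omega$ in a convex neighbourhood of $t_1\lambda$ containing $\omega_0$. The ample part of this neighbourhood is connected, so there the lift equals $\sigma_{\beta,s\omega}$. This proves convergence.

In the situation of Theorem \ref{teo:vilches}, let $E$ be a null sheaf of minimal multiplicity. Then $(\beta-K_X/2).[E]=\chi(E)\in\Z$. On an ADE fibre we have $-[E]^2=\chi(E,E)\le2$, so $[E]$ is a positive root. A chain as in the theorem is its own fundamental cycle and has genus zero, so it is the scheme-theoretic fibre \cite{Art66}. The indecomposable sheaf $E$ is then a line bundle on a subchain \cite{DG01}. Both observations also appear in \cite[\S4]{Vil25}. The excluded hyperplanes form a locally finite family, so their complement is open, and it lies in $\Omega_f$.
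\end{proof}

\subsection{Blow-ups}

\begin{proof}[Proof of Corollary \ref{cor:blowup}]
Let $\Delta$ be the exceptional divisor and let $P=\bigoplus_{j=0}^{r-1}\O(-j\Delta)$. We have $R^lf_*\O(k\Delta)=0$ for $l>0$ and $k<r$. Locally on $Y$, the variety $X$ embeds in $\P^{r-1}_Y$ with $\O(1)=\O(-\Delta)$, so $P$ generates. Thus $P$ is $f$-tilting.

For $G\in\DC_f$, put $d_j(G)=\chi(\O(-j\Delta),G)$. Let $A(r,j)>0$, for $0\le j<r$, be the Eulerian numbers. We claim that
\[ \ch_n(G)=\sum_{j=0}^{r-1}\frac{A(r,j)}{r!}\,d_j(G),\qquad-\Delta.[G]=\sum_{j=0}^{r-2}\frac{A(r-1,j)}{(r-1)!}\bigl(d_j(G)-d_{j+1}(G)\bigr). \]
This is clear for points. It remains to check it for $G=\O_F(k)$, where $F\cong\P^{r-1}$ is a fibre. By Grothendieck--Riemann--Roch, the two left-hand sides are
\[ \frac{(k+1)^r-k^r}{r!}\qquad\text{and}\qquad\frac{(k+1)^{r-1}-k^{r-1}}{(r-1)!}. \]
Also $d_j(G)=\binom{k+r-1-j}{r-1}$. Both formulas now follow by taking differences in Worpitzky's identity $k^r=\sum_jA(r,j)\binom{k+r-1-j}{r}$, for $r$ and for $r-1$.

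On $\A_P$ the $d_j$ are nonnegative, and they do not all vanish on a nonzero object. By the first formula, Theorem \ref{teo:tilting} applies with $\gamma=1$. For $x\notin\Delta$ the object $\O_x$ is simple. For $x\in\Delta$, a nonzero proper subobject $G\subset\O_x$ has $(d_0,\dots,d_{r-1})=(1,\dots,1,0,\dots,0)$, with both values occurring, because $\O(-\Delta)$ is $f$-globally generated. By the second formula, $-\Delta.[G]>0$. An ample class $\omega$ near $t\lambda$ restricts to the fibres as $-s\Delta$, with $s>0$ small. So $\Im Z_{0,\omega}(G)=-s\Delta.[G]+O(s^3)>0$, and Lemma \ref{lem:points} concludes.
\end{proof}

\begin{thebibliography}{AGH19}
\bibitem[AB13]{AB13} D. Arcara and A. Bertram, \emph{Bridgeland-stable moduli spaces for $K$-trivial surfaces}, J. Eur. Math. Soc. 15 (2013).
\bibitem[AGH19]{AGH19} B. Antieau, D. Gepner and J. Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. 216 (2019).
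\bibitem[AJS03]{AJS03} L. Alonso Tarr\'io, A. Jerem\'ias L\'opez and M. J. Souto Salorio, \emph{Construction of $t$-structures and equivalences of derived categories}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem[AK07]{AK07} L. \'Alvarez-C\'onsul and A. King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. 168 (2007).
\bibitem[AP06]{AP06} D. Abramovich and A. Polishchuk, \emph{Sheaves of $t$-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).
\bibitem[Art66]{Art66} M. Artin, \emph{On isolated rational singularities of surfaces}, Amer. J. Math. 88 (1966).
\bibitem[Bay19]{Bay19} A. Bayer, \emph{A short proof of the deformation property of Bridgeland stability conditions}, Math. Ann. 375 (2019).
\bibitem[Bri02]{Bri02} T. Bridgeland, \emph{Flops and derived categories}, Invent. Math. 147 (2002).
\bibitem[Bri07]{Bri07} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).
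\bibitem[Bri08]{Bri08} T. Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).
\bibitem[Che26]{Che26} Y. Cheng, \emph{A remark on the full support property}, arXiv:2608.14540.
\bibitem[Cho24]{Cho24} T.-Y. Chou, \emph{Stability condition on a singular surface and its resolution}, arXiv:2411.19768.
\bibitem[Cho26]{Cho26} T.-Y. Chou, \emph{Stability manifolds and resolutions of singularities}, arXiv:2611.21297.
\bibitem[Del25]{Del25} H. Dell, \emph{Stability conditions on free abelian quotients}, arXiv:2307.00815.
\bibitem[DG01]{DG01} Yu. Drozd and G.-M. Greuel, \emph{Tame and wild projective curves and classification of vector bundles}, J. Algebra 246 (2001).
\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge Univ. Press, 2010.
\bibitem[HV07]{HV07} L. Hille and M. Van den Bergh, \emph{Fourier--Mukai transforms}, in Handbook of tilting theory, Cambridge Univ. Press, 2007.
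\bibitem[Li26]{Li26} C. Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.
\bibitem[LiZ26]{LiZ26} Z. Li, \emph{Stability conditions on twisted derived categories I: existence and full numerical support}, arXiv:2611.16953.
\bibitem[LLL+26]{LLL26} C. Li, Zhiyu Liu, Ziqi Liu, E. Macr\`i, A. Perry, P. Stellari and X. Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.
\bibitem[MS17]{MS17} E. Macr\`i and B. Schmidt, \emph{Lectures on Bridgeland stability}, in Moduli of curves, Springer, 2017.
\bibitem[Ope26]{Ope26} OpenAI, \emph{Prescribed large-volume charges on threefolds with trivial canonical bundle}, preprint, github.com/openai/math, 2026.
\bibitem[Pol07]{Pol07} A. Polishchuk, \emph{Constant families of $t$-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).
\bibitem[PR03]{PR03} M. Popa and M. Roth, \emph{Stable maps and Quot schemes}, Invent. Math. 152 (2003).
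\bibitem[Tod13]{Tod13} Y. Toda, \emph{Stability conditions and extremal contractions}, Math. Ann. 357 (2013).
\bibitem[Tod14]{Tod14} Y. Toda, \emph{Stability conditions and birational geometry of projective surfaces}, Compos. Math. 150 (2014).
\bibitem[TX22]{TX22} R. Tramel and B. Xia, \emph{Bridgeland stability conditions on surfaces with curves of negative self-intersection}, Adv. Geom. 22 (2022).
\bibitem[VdB04]{VdB04} M. Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. 122 (2004).
\bibitem[Vil25]{Vil25} N. Vilches, \emph{Stability conditions on surfaces and contractions of curves}, arXiv:2508.07019.
\end{thebibliography}

\end{document}
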